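# Optimal Brownian Bridge Approximation for Monitoring Processes in Any Dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hjort and Koning showed that the standardised cumulative score process of a regular model with $p$ parameters tends to $p$ independent Brownian bridges when the parameters are constant. We prove a finite-sample version which holds in every dimension and assumes only that the data are exchangeable. If $h$ is the largest leverage of the estimated scores, a single coupling brings the process within $C\sqrt h\log(e/h)$ of the bridges in each direction, with exponential tails and an absolute constant $C$. In Euclidean norm the error is of order $\sqrt{hp\log(e/h)}+\sqrt h\log(e/h)$. Both bounds are attained, up to constants, over the whole range of sample sizes, dimensions and leverages. A refinement for outlying scores gives the classical rates under exponential and polynomial moment conditions. We also obtain a Komlós–Major–Tusnády theorem for bounded isotropic i.i.d. vectors in which the known dimension factor $p^{23/4}$ is reduced to $p^{1/2}$.

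**Key words:** Brownian bridges; constancy of parameters; exchangeability; high dimension; leverage; strong approximation

## 1. Introduction and summary

How far is a cumulative score plot from a Brownian bridge when the sample is finite? How many parameters can be monitored together before this picture fails? And how much of the usual likelihood regularity is needed?

The main result of Hjort and Koning [12], their (2.4), is a weak limit theorem for a fixed regular model; see also [14]. We replace it by a coupling inequality whose constants depend on neither the model, the sample size $n$, nor the number $p$ of parameters. The estimator need not be consistent, and the model need not be correct. The error is governed by the leverages of the estimated scores, which can be computed from the data.

Section 2 states the result, and Section 3 constructs the coupling, with one lemma deferred to the appendix. Section 4 shows that the bounds cannot be improved. Section 5 treats regular models, regressions with many covariates, and ordinary partial sums. Section 6 records what is not covered.

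The closest earlier work concerns sums of independent vectors, following Komlós, Major and Tusnády [15] and Sakhanenko [21]. Take summands with identity covariance and length of order $\sqrt p$, and divide the partial sums by $\sqrt n$. Zaitsev's theorem [23] gives a uniform Euclidean error of order $p^{25/4+\alpha}n^{-1/2}\log(ep)\log n$ for any $\alpha>0$. Mies and Steland [16] reduce the dependence on $p$ at the price of a slower rate in $n$. The recent theorem of Fang, Su, Wang and Wang [11] gives $p^{3/4}n^{-1/4}\log n$. Our bound in this situation is
$$p\,(\log n/n)^{1/2}+(p/n)^{1/2}\log n ,$$
and only the second term is needed for the largest componentwise error.

Several ingredients are borrowed. Conditioning on the unordered sample is the permutation principle of change point analysis [2]. Limit theorems and couplings for permuted sums in fixed dimension are in [5, Section 24] and [9]. We use the dyadic scheme of [15] and, as in Chatterjee [8], carry a quadratic penalty through the induction. In one dimension, this scheme was combined with sampling without replacement in [4] and [22]. Transport along a Gaussian smoothing goes back to [17] and was used for central limit theorems in [6] and [10]. Ruan [20] finds one coupling which controls all coordinates of a single sum in mean square. What is new here is an exponential bound in every direction, free of the dimension, which survives all levels of the dyadic scheme.

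## 2. Monitoring processes in arbitrary dimension

Throughout, $c$ and $C$ are positive absolute constants which may change from line to line. We write $|\cdot|$ for the Euclidean norm and $\|\cdot\|_r$ for the $L^r$ norm.

*2.1. Standardised scores and leverages.* Let $O_i$ be the $i$th observation, including covariates if there are any. The hypothesis is
$$H_0\colon\ O_1,\ldots,O_n\text{ are exchangeable}.$$
Let $\mathcal S$ be the $\sigma$-field generated by the symmetric functions of the data. Let $\hat\theta$ be any $\mathcal S$-measurable estimator and $u$ any measurable score function with values in $\mathbb R^p$. Write $\hat u_i$ for $u(O_i,\hat\theta)$ minus the average of these vectors; the average is zero when $\hat\theta$ solves the score equation.

We take $\hat K=n^{-1}\sum\hat u_i\hat u_i^\top$ to be nonsingular, since otherwise one may work in its range. Put
$$q_i=(n\hat K)^{-1/2}\hat u_i,\qquad M_n(t)=\sum_{i\le[nt]}q_i\quad\text{for }0\le t\le1 .$$
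This is the canonical monitoring process of [12], in the model-robust form of their Section 7.1. Model-based standardisation is treated in Section 5.1. By construction,
$$\sum q_i=0,\qquad\sum q_iq_i^\top=I_p. \tag{2.1}$$

The leverages are the numbers $|q_i|^2$, and their maximum $h$ lies in $[p/n,1)$. Call $\tau\in(0,1]$ *admissible* if
$$\sum_{i\colon|q_i|>\tau}\exp(|q_i|/\tau)\le\tau^{-2}. \tag{2.2}$$
The value $\tau=\sqrt h$ is always admissible. Smaller values are admissible when only a few scores are large. Since $x^2\le4e^{x-2}$ for $x\ge0$, (2.1) and (2.2) give $p\le n\tau^2+4e^{-2}$, and hence
$$n\tau^2\ge p/3. \tag{2.3}$$

*2.2. The main result.* For a vector $W^0$ of $p$ independent Brownian bridges and a unit vector $\omega$, write
$$\Delta(\omega)=\sup_t|\omega^\top\{M_n(t)-W^0(t)\}|,\qquad\Delta=\sup_t|M_n(t)-W^0(t)|.$$

**Theorem 1:** *Assume $H_0$. Let $\tau$ be admissible and $\mathcal S$-measurable, for instance $\tau=\sqrt h$, and put $L=\log(e/\tau)$. On an enlarged probability space there is a $W^0$, independent of $\mathcal S$, such that for every unit vector $\omega$,*
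$$\mathrm E\Bigl[\exp\Bigl\{\frac{\Delta(\omega)}{C\tau}\Bigr\}\Bigm|\mathcal S\Bigr]\le\frac e\tau. \tag{2.4}$$
*For each $s\ge0$, each of the following has conditional probability at least $1-e^{-s}$:*
$$\max_{j\le p}\sup_t|M_{n,j}(t)-W^0_j(t)|\le C\tau(L+\log p+s), \tag{2.5}$$
$$\Delta\le C\tau\bigl\{\sqrt{p(L+s)}+L+s\bigr\}. \tag{2.6}$$
*In particular, $\mathrm E[\Delta^2\mid\mathcal S]^{1/2}\le C\tau(\sqrt{pL}+L)$.*

We first derive the other claims from (2.4), working given $\mathcal S$. Markov's inequality and a union bound give (2.5). They also give $\|\Delta(\omega)\|_r\le C\tau(L+r)$ for $r\ge1$.

Let $U$ be uniform on the unit sphere and independent of everything else. For integers $k\ge1$,
$$\mathrm E\,U_1^{2k}=\prod_{i<k}\frac{2i+1}{p+2i}\ge\Bigl\{\frac{k}{e(p+2k)}\Bigr\}^k,\qquad\mathrm E\,\Delta^{2k}\;\mathrm E\,U_1^{2k}\le\mathrm E\,\Delta(U)^{2k}.$$
With $k=\lceil L+s\rceil$ this yields $\|\Delta\|_{2k}\le C\tau(\sqrt{pk}+k)$. Both (2.6) and the mean square bound follow.

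**Remark:** The process $M_n$ has a jump of length $\sqrt h$, so under any coupling $\Delta(\omega)\ge\sqrt h/2$ in the direction of that jump. Thus, whatever the dimension, the directional errors can be made uniformly small if and only if $h\to0$.

## 3. Construction of the bridges

This section proves (2.4). Given $\mathcal S$, the $q_i$ are $n$ fixed vectors, attached to $n$ items, in uniformly random order. We construct such an order jointly with $W^0$. The construction is measurable in the vectors and in $\tau$, so $W^0$ can afterwards be attached to the data through its conditional law given the ordered vectors. Its law given $\mathcal S$ is always the same, which gives the independence.

Call a variable $\eta\ge0$ *light*, given a $\sigma$-field, if the conditional mean of $\exp(c\eta)$ is at most 2 for an absolute constant $c$. Absolute constants are light, and so are sums of boundedly many light variables. By Markov's inequality, if $\|X\|_r\le C(r+\phi)$ for all $r\ge2$, then $|X|\le C'\phi+\eta$ with $\eta$ light.

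*3.1. Blocks and covariance mismatch.* Put $\xi_i=q_i/\tau$. A *block* is a set of $m$ consecutive positions, and its *size* is $a=m/(n\tau^2)$. By (2.3), $a\le3m$.

The root block contains all positions and has size $a_0=\tau^{-2}$. A block with $a>6$ is split into two children, consisting of its first $k=[m/2]$ and its last $m-k$ positions. The other blocks are terminal. Each child has between $1/3$ and $2/3$ of the size of its parent. Hence all sizes are at least 1, there are at most $a_0$ terminal blocks, and every branch has length at most $CL$.

Fix a unit vector $\omega$; the construction will not depend on it. For a nonnegative definite matrix $A$ and $a>0$, define the *mismatch*
$$\Phi(A,a)=\omega^\top(A-aI)^2(A+aI)^{-1}\omega=\min_y\bigl\{(\omega-y)^\top A(\omega-y)+|Ay-a\omega|^2/a\bigr\}. \tag{3.1}$$
The minimum is attained at $y=2a(A+aI)^{-1}\omega$. For this $y$, and $z=\omega-y$,
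$$|y|\le2,\quad|z|\le1,\quad y^\top Ay\le a,\quad Ay-a\omega=az,\quad\Phi(A,a)=z^\top Az+a|z|^2. \tag{3.2}$$
All of this is checked coordinatewise in an eigenbasis of $A$.

*3.2. Random signs and random pairs.* The first lemma is proved in the appendix.

**Lemma 1:** *Let $a\ge1$ and $K\ge1$. Let $v_1,\ldots,v_k\in\mathbb R^p$ satisfy $\sum_{|v_j|>K}|v_j|^6\le Ka$, and put $V=\sum v_jv_j^\top$. There is a coupling of independent fair signs $\varepsilon_j$ with $G\sim N_p(0,aI)$ such that, for all unit $\omega$ and all $r\ge2$,*
$$\Bigl\|\omega^\top\Bigl(\sum\varepsilon_jv_j-G\Bigr)\Bigr\|_r\le C_K\{r+\Phi(V,a)\},$$
*where $C_K$ depends on $K$ only.*

**Lemma 2:** *Arrange $m\ge2$ items uniformly at random in $[m/2]$ ordered pairs, with one item left over if $m$ is odd. Let $f(i,i')$ be Euclidean vectors with $|f(i,i')|\le b_i+b_{i'}$, where $b_i\ge0$. Let $T$ be the sum of $f$ over the pairs. Then $|T-\mathrm ET|^2/\sum b_i^2$ is light.*

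*Proof.* Number the items so that $b_i$ is nonincreasing. If $m$ is odd, add a last dummy item with $b=0$, and let $f$ vanish on its pair. Reveal the pairs one at a time, always taking the pair which contains the first unrevealed item. At step $j$ every unrevealed item has $b_i\le b_j$.

The completions of any two outcomes of this step correspond one-to-one, by interchanging the two partners and, if necessary, reversing the revealed pair. This alters at most two pairs. The Doob martingale of $T$ therefore has $j$th increment of length at most $8b_j$. Pinelis' inequality [18, Theorem 3.5] states that a Hilbert space martingale with increments bounded by $c_j$ moves a distance $x$ with probability at most $2\exp\{-x^2/(2\sum c_j^2)\}$. The lemma follows. ∎

*3.3. Trimming.* This step is void when $\tau=\sqrt h$. Say that item $i$ has class $\kappa\in\{1,2,\ldots\}$ if $\kappa<|\xi_i|\le\kappa+1$. By (2.2), class $\kappa$ has $n_\kappa\le a_0e^{-\kappa}$ members.

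Pass down the tree of blocks. Whenever a block of size $a$ holds more than $100\,ae^{-\kappa/4}$ untrimmed items of class $\kappa$, replace all their vectors by zero, in that block and its descendants. Nothing is trimmed at the root. After trimming, the current vectors of any block satisfy
$$\sum_{|\xi_i|>1}\exp(|\xi_i|/8)\le Ca. \tag{3.3}$$

Since $a\le3m$, the average of these vectors over the block, or over either child, has length at most $C$. Let $d_i$ be the current vectors minus their average over the block. There is then an absolute $C_0\ge1$ such that, calling $i$ *large* when $|d_i|>C_0$,
$$\sum_{\text{large}}\exp(|d_i|/8)\le Ca,\qquad\sum_{\text{large}}|d_i|^6\le Ca. \tag{3.4}$$

**Lemma 3:** *Let the items be in uniformly random order. Let $R$ be the total length $\sum|\xi_i|$ of the vectors trimmed in the blocks of a fixed branch. Then $\mathrm E\exp(R/2)\le2$.*

*Proof.* Each class is trimmed at most once along the branch. If this affects $j$ items of class $\kappa$, they all lie in the first block of the branch whose size is below $je^{\kappa/4}/100$.

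Suppose that distinct items are assigned target blocks on the branch. The targets are nested. Placing the items with the smallest targets first, we see that all of them hit their targets with probability at most the product of the ratios $a/a_0$. Summing over the possible trimmed sets, and using $\binom{n_\kappa}j\le(en_\kappa/j)^j$, gives
$$\mathrm Ee^{R/2}\le\prod_\kappa\Bigl\{1+\sum_{j\ge1}\binom{n_\kappa}j\Bigl(\frac{je^{\kappa/4}}{100a_0}\Bigr)^je^{(\kappa+1)j/2}\Bigr\}\le\prod_\kappa\Bigl\{1+\sum_{j\ge1}\Bigl(\frac{e^{3/2-\kappa/4}}{100}\Bigr)^j\Bigr\}<2.\qquad∎$$

*3.4. The coupling.* We proceed level by level, treating the blocks of one level independently given the earlier levels.

In a nonterminal block, first trim. Then pair the items uniformly at random, leaving one item $*$ over if $m$ is odd; put $d_*=0$ if $m$ is even. For the $j$th pair $\{i,i'\}$, with $i<i'$, let $v_j=d_i-d_{i'}$. By (3.4), Lemma 1 applies with an absolute $K$. Draw the signs and $G$ from that lemma.

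Send $i$ to the left child and $i'$ to the right child if $\varepsilon_j=1$, and conversely otherwise. Send $*$ to the right. Put
$$S=\sum_{\text{left}}d_i=\tfrac12\Bigl(\sum\varepsilon_jv_j-d_*\Bigr),\qquad\Gamma=\Bigl\{\frac km\Bigl(1-\frac km\Bigr)\Bigr\}^{1/2}G .$$
Starting from $W^0(0)=W^0(1)=0$, define $W^0/\tau$ at the splitting point as $\Gamma$ plus the linear interpolation of its values at the two ends of the block.

In a terminal block, trim and then order the items uniformly. Complete $W^0/\tau$ by adding an independent $p$-dimensional Brownian bridge of duration $a$ to the linear interpolation.

Given the past, each split is uniform and each $G$ is $N_p(0,aI)$. So the final order is uniform, and $W^0$ is a standard $p$-dimensional Brownian bridge by Lévy's construction.

*3.5. One step along a branch.* For a block of size $a$, let $A=\sum d_id_i^\top$ and $\Phi=\Phi(A,a)$. Primes refer to a specified child $B'$ after its trimming, and $R'$ is the total length trimmed in $B'$.

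**Lemma 4:** *In a nonterminal block there are $\eta$ and $\eta'$, light given the earlier levels, such that*
$$|\omega^\top(S-\Gamma)|\le C\Phi+\eta,\qquad\Phi'\le\tfrac9{10}\Phi+\eta'+CR'.$$

*Proof.* Take $y$ and $z$ from (3.2), and put $w_i=d_i^\top y$. Treating large items separately, (3.2) and (3.4) give
$$\sum w_i^2\le a,\qquad\sum w_i^2|d_i|^2\le Ca,\qquad\sum(d_i^\top z)^4\le C\Phi. \tag{3.5}$$

For the first claim, let $V=\sum v_jv_j^\top$. Then $z^\top Vz\le2z^\top Az$ and
$$Vy=Ay-T-w_*d_*,\qquad\text{where }T=\sum_{\text{pairs}}(w_id_{i'}+w_{i'}d_i).$$
If $i'$ is not large, $|w_id_{i'}|\le C_0|w_i|$. Otherwise $|w_id_{i'}|\le2\max(|d_i|,|d_{i'}|)^2$, and the maximum belongs to a large item. So Lemma 2 applies with $b_i=C|w_i|+C|d_i|^21\{i\text{ large}\}$, and $\sum b_i^2\le Ca$.

Two given items are paired with probability at most $1/(m-1)$, and $\sum d_i=0$. Hence $|\mathrm ET|\le|Ay|/(m-1)\le C$, and $|T|^2/a$ is light. Also $|w_*d_*|^2\le Ca$. Using $y$ as a trial vector in (3.1),
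$$\Phi(V,a)\le2z^\top Az+3a|z|^2+3\bigl(|T|^2+|w_*d_*|^2\bigr)/a\le3\Phi+\text{light}.$$

Lemma 1, applied given the pairing, now bounds $|\omega^\top(\sum\varepsilon_jv_j-G)|$ by $C\Phi$ plus a light variable. The length $|d_*|$ is light by (3.4), since $*$ is uniform among $m\ge a/3$ items. Finally, $\omega^\top(\Gamma-G/2)$ is normal with variance at most $a/m^4\le3$. This proves the first claim.

For the second claim, let $\lambda=a'/a\in[1/3,2/3]$, and consider the mean zero variables
$$X_1=\sum_{B'}(d_i^\top z)^2-\lambda z^\top Az,\qquad X_2=\sum_{B'}w_id_i-\lambda Ay,\qquad X_3=\sum_{B'}w_i .$$
Here the $d_i$ are those of the parent. Apply Lemma 2 with $f$ depending only on the member of the pair sent to the left; for the right child the $X$s merely change sign. By (3.5), the variables $X_1^2/\Phi$, $|X_2|^2/a$ and $X_3^2/a$ are light. (If $\Phi=0$, then $X_1=0$.)

Let $\bar d$ be the average of the $d_i$ over $B'$, so that $|\bar d|\le C$. The matrix of the child before its trimming is $A^\circ=\sum_{B'}d_id_i^\top-m'\bar d\bar d^\top$. Therefore
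$$z^\top A^\circ z\le\lambda z^\top Az+X_1,\qquad A^\circ y-a'\omega=\lambda az+X_2-X_3\bar d .$$

Trimming moves the average over $B'$ by at most $R'/m'$, and this average is bounded both before and after. So
$$A'-A^\circ=-\sum_{\text{trimmed}}\xi_i\xi_i^\top+\Theta,$$
where $\Theta$ has operator norm at most $CR'$. It follows that $z^\top A'z\le z^\top A^\circ z+CR'$. By the Cauchy–Schwarz inequality and (3.3) for the parent,
$$|(A'-A^\circ)y|^2\le C\Bigl(\sum_{\text{trimmed}}|\xi_i|^2\Bigr)^2\le CR'\sum_{\text{trimmed}}|\xi_i|^3\le CaR'.$$

Now use the parent's $y$ as a trial vector for $\Phi'$, together with $|x+x'|^2\le\frac65|x|^2+6|x'|^2$. This gives
$$\Phi'\le\lambda z^\top Az+\tfrac65\lambda a|z|^2+X_1+C\bigl(|X_2|^2+X_3^2\bigr)/a+CR'.$$
The first two terms sum to at most $\frac45\Phi$, and $X_1\le\Phi/10+3X_1^2/\Phi$. ∎

*3.6. Adding up the errors.* For a block $B$, let $P_B$ be the piecewise linear path through the partial sums of its $d_i$.

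First let $B$ be terminal with $m\ge2$; for $m=1$ the path is zero. Let $s_j$ be the $j$th partial sum of the $\omega^\top d_i$. Then $s_j/(m-j)$ is a martingale for $j<m$. Apply Doob's inequality up to $k=[m/2]$, from each end of the block, and then Lemma 2. For $r\ge2$,
$$\bigl\|\max_j|s_j|\bigr\|_r\le8\|s_k\|_r\le C(r\,\omega^\top A\omega)^{1/2}.$$
By (3.2), $\omega^\top A\omega\le2a+2\Phi\le12+2\Phi$. Hence $\sup|\omega^\top P_B|$ is at most $C\Phi$ plus a light variable. The supremum in direction $\omega$ of the Brownian bridge added in $B$ is light, since $a\le6$.

Next let $B$ be nonterminal. On its child $B'$ we have $P_B=\Lambda S+P_{B'}$, up to an error of length at most $R'$. Here $\Lambda$ is the tent function which is 0 at the ends of $B$ and 1 at its splitting point. The deviation of $W^0/\tau$ from its linear interpolation over $B$ satisfies the same identity exactly, with $\Gamma$ in place of $S$.

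Fix a branch $B_0\supset\cdots\supset B_D$. The path $\tau P_{B_0}$ is the linear interpolation of $M_n$. By the above and Lemma 4,
$$\sup_{B_D}|\omega^\top(P_{B_0}-W^0/\tau)|\le C\sum_{\ell\le D}\Phi_\ell+\sum_{\ell\le D}\eta_\ell+R .$$
By (2.1), $\Phi_0=0$. Summing the second inequality of Lemma 4 gives $\sum_{\ell\le D}\Phi_\ell\le10\sum_{\ell<D}\eta'_\ell+CR$.

The supremum is thus at most $CR$ plus a sum of $D+1$ variables. Each of these is light given the earlier levels, and is determined at its own level. Successive conditioning, Lemma 3 and the Cauchy–Schwarz inequality give
$$\mathrm E\exp\Bigl\{c\sup_{B_D}|\omega^\top(P_{B_0}-W^0/\tau)|\Bigr\}\le2^{D+1}.$$

There are at most $\tau^{-2}$ branches, and $D\le CL$. Also $|M_n-\tau P_{B_0}|\le\max|q_i|\le2\tau L$ by (2.2). Hence $\mathrm E\exp\{c\Delta(\omega)/\tau\}\le e^{CL}$. Jensen's inequality gives (2.4), which completes the proof of Theorem 1.

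## 4. Optimality of the bounds

Consider the multinomial model for a die with faces $0,1,\ldots,p$, as in Example 4 of [12]. Suppose that each of the faces $1,\ldots,p$ has occurred $N\ge1$ times in $n\ge(p+1)N$ throws. A face occurring $N'$ times has leverage $1/N'-1/n$, so $h=1/N-1/n$. Up to a constant factor in $h$, these samples realise every possible triple $(n,p,h)$.

**Theorem 2:** *Put such a sample in uniformly random order, and let $\tau=\sqrt h$ and $L=\log(e/\tau)$. Every coupling of $M_n$ with $p$ independent Brownian bridges satisfies*
$$\sup_{|\omega|=1}\mathrm E\,\Delta(\omega)\ge c\tau L,\qquad(\mathrm E\,\Delta^2)^{1/2}\ge c\tau(\sqrt{pL}+L).$$

*Proof.* Here $\tau$ is of order $N^{-1/2}$ and $L$ is of order $\log(2N)$. Let $\rho=N/n\le1/2$, and let $Y_i$ be the face at throw $i$. The centred face indicators span the same space as the scores. So for $f=1,\ldots,p$ there is a vector $\omega_f$ with
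$$\omega_f^\top q_i=N^{-1/2}(1\{Y_i=f\}-\rho).$$
By (2.1), the Gram matrix of these vectors has entries $\delta_{fg}-\rho$, and so is at most $I$. Write $M^f=\omega_f^\top M_n$, $W^f=\omega_f^\top W^0$ and $e_f=M^f-W^f$. Then $\sum_fe_f(t)^2\le\Delta^2$, and $W^f$ is $(1-\rho)^{1/2}$ times a standard bridge.

The variable $M^f(\frac12)$ lies in a shifted lattice of spacing $N^{-1/2}$, while $W^f(\frac12)$ is normal with variance between $1/8$ and $1/4$. As in [24], this proves both claims for bounded $N$. We may therefore take $N$ large.

The term $\tau L$ comes from an increment argument in the spirit of [3]. Over an interval of length $a\le1/2$, the process $M^1$ decreases by at most $(Na+1)/\sqrt N$. The increments of $W^1$ over $[1/a]$ disjoint such intervals are at mutual $L^2$ distance at least $\sqrt a$. By Sudakov's minoration, the largest decrease among them has mean at least $c\{a\log(1/a)\}^{1/2}$. Hence
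$$2\,\mathrm E\sup|e_1|\ge c\{a\log(1/a)\}^{1/2}-(Na+1)/\sqrt N .$$
Take $a=\delta N^{-1}\log N$ with $\delta$ a small constant. The right side is then at least $cN^{-1/2}\log N$. This proves the first claim, and the second one when $p=1$.

Now let $p\ge2$, so that $\rho\le1/3$. We show that skewness forces an error at every scale. Let $H$ be the normalised Haar function of a dyadic interval of length $a\ge8/N$, positive on the right half. Put $X=\int M^fH\,dt$ and $X'=\int W^fH\,dt$.

The numbers $c_i=\int_{i/n}^1H\,dt$ form a tent of height $\sqrt a/2$, and $n^{-1}\sum c_i^j$ is of order $a^{1+j/2}$ for $j=1,\ldots,4$. The variable $\sqrt NX$ is the sum of $N$ draws without replacement from the centred values $c_i-\bar c$. Let $\mu_j$ be the $j$th moment of these values. For $a$ below a small constant $a_*$ we have $\mu_3\ge ca^{5/2}$, and so
$$\mathrm EX^3=N^{-1/2}\frac{(n-N)(n-2N)}{(n-1)(n-2)}\,\mu_3\ge cN^{-1/2}a^{5/2}.$$

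A convex function of a sample sum has no larger mean without replacement than with replacement [13, Theorem 4]. Hence $\mathrm EX^4\le\mu_4/N+3\mu_2^2\le Ca^4$. The variable $X'$ is centred normal with variance at most $a^2$. Therefore
$$cN^{-1/2}a^{5/2}\le\mathrm E(X^3-X'^3)\le\|X-X'\|_2\,\|X^2+XX'+X'^2\|_2\le Ca^2\|X-X'\|_2 ,$$
that is, $\mathrm E(\int e_fH\,dt)^2\ge ca/N$.

There are $1/a$ Haar functions at scale $a$, and at least $c\log N$ dyadic scales between $8/N$ and $a_*$. Bessel's inequality gives $\mathrm E\int e_f^2\,dt\ge cN^{-1}\log N$. Summing over $f$ yields $\mathrm E\Delta^2\ge cpN^{-1}\log N$. ∎

## 5. Examples and applications

*5.1. Regular models of fixed dimension.* Suppose that, with probability tending to one, $|q_i|\le U_i/\sqrt n$ for all $i$, where the $U_i$ are i.i.d. This holds for a consistent root of the score equation with i.i.d. data, if $\hat K$ has a nonsingular limit and $U_i$ is a suitable multiple of a local envelope of the score. Then $\tau=b/\sqrt n\le1$ is admissible as soon as
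$$\sum_{U_i>b}\exp(U_i/b)\le n/b^2 .$$

**Example 1:** If $U_i$ has an exponential moment, a large constant $b$ will do, by the law of large numbers. Hence $\Delta=O_p(n^{-1/2}\log n)$.

**Example 2:** If $\mathrm EU_i^r<\infty$ for some $r>2$, take $b=\epsilon n^{1/r}/\log n$. The sum has $O_p((\log n)^r)$ terms. Each is $n^{o_p(1)}$, because $\max U_i=o_p(n^{1/r})$. Since $n/b^2$ grows like a power of $n$, the condition holds with probability tending to one. Letting $\epsilon\to0$ slowly gives $\Delta=o_p(n^{1/r-1/2})$.

These are the classical rates for sums, with no loss from estimating the parameter.

If a model-based, $\mathcal S$-measurable information matrix $\hat J$ is used in place of $\hat K$, the monitoring process becomes $HM_n$ with $H=\hat J^{-1/2}\hat K^{1/2}$. We have
$$HM_n-W^0=H(M_n-W^0)+(H-I)W^0 .$$
As $W^0$ is independent of $\mathcal S$, the supremum of the last term has conditional $L^2$ norm at most $C$ times the Frobenius norm of $H-I$. So the limit theorem (2.4) of [12] follows whenever $h\to_p0$ and $H\to_pI$.

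*5.2. Regression with many covariates.* Let $F$ be the distribution function of the maximum absolute value of a Brownian bridge. Its hazard rate at $x$ is at most $C(1+x)$, and $1-F(x)\le2e^{-2x^2}$. So $F^p$ has density at most $C\sqrt{\log2p}$. Taking $s=L$ in (2.5), and using (2.3), we obtain
$$\sup_x\Bigl|\mathrm P\Bigl\{\max_j\sup_t|M_{n,j}(t)|\le x\Bigm|\mathcal S\Bigr\}-F(x)^p\Bigr|\le C\tau\log n\,\sqrt{\log2p}.$$

**Example 3:** In logistic regression with uniformly bounded covariates, $h=O(p/n)$ provided the eigenvalues of $\hat K$ stay away from zero. The simultaneous band for all $p$ monitoring plots then has the correct asymptotic level when $p(\log n)^3/n\to0$. The Euclidean error $\Delta$ tends to zero when $p^2\log n/n\to0$. By Theorem 2, the latter condition is also necessary for mean square convergence in the case of a balanced die.

*5.3. Ordinary partial sums.* Theorem 1 also applies to sums which are not tied down at the end.

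**Corollary:** *Let $X_1,X_2,\ldots$ be i.i.d. in $\mathbb R^p$ with mean zero, identity covariance and $|X_i|\le\beta$. Let $n\ge\max(2,\beta^2)$. The partial sums $S_k$ can be coupled with a standard Gaussian random walk $G_k$ so that*
$$\Bigl\|\max_{k\le n}\max_{j\le p}|S_{k,j}-G_{k,j}|\Bigr\|_2\le C\beta\log n,\qquad\Bigl\|\max_{k\le n}|S_k-G_k|\Bigr\|_2\le C\beta\bigl(\sqrt{p\log n}+\log n\bigr).$$

*Proof.* Note that $p\le\beta^2\le n$. Take $m=n^6$ observations, with score $X_i-\theta$. The Frobenius norm of $\hat K-I$ has second moment at most $C\beta^4/m\le Cn^{-4}$. It is therefore at most $1/2$ outside an event of probability $Cn^{-4}$.

Outside that event, $\tau=3\beta/\sqrt m$ is admissible, and we take $W^0$ from Theorem 1. On that event we take $W^0$ independent of the data. With an independent standard normal vector $Z$, the sequence $G_k=\sqrt m\,W^0(k/m)+kZ/\sqrt m$ is a standard Gaussian random walk. Outside the exceptional event,
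$$S_k-G_k=\sqrt m\,\hat K^{1/2}(M_m-W^0)(k/m)+\sqrt m\,(\hat K^{1/2}-I)W^0(k/m)+k(\bar X_m-Z/\sqrt m).$$

The first term obeys the two bounds by (2.4) and (2.6). The maxima of the other two terms over $k\le n$ have $L^2$ norm at most $C$. The exceptional event contributes at most $C\beta$, by Hölder's inequality and $\|\max_{k\le n}|S_k-G_k|\|_4\le Cn\beta$. ∎

For the same summands, the bound in [23] is of order $\beta p^{23/4+\alpha}\log(ep)\log n$.

## 6. Supplementary remarks

*6.1. Weighted processes.* Let $K$ be a scalar, $\mathcal S$-measurable weight function of bounded variation. Integration by parts bounds the uniform distance between $\int_0^tK\,dM_n$ and $\int_0^tK\,dW^0$ by $\Delta$ times the sum of $\sup|K|$ and the variation of $K$. So Theorem 1 carries over to such weighted monitoring processes.

*6.2. What is not covered.* Exchangeability is essential to the proof. Fixed or trending designs, Markov chains and time series are not treated. For sums, [23] allows non-identically distributed summands under directional moment conditions, and [11] allows arbitrary covariance with only four moments; the corollary does not include those cases. Theorem 2 is a worst-case statement for given $(n,p,h)$, and particular samples may admit better couplings. We have not tried to make the constants numerically useful.

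## References

[1] Ambrosio, L., Gigli, N. and Savaré, G. (2008). *Gradient Flows in Metric Spaces and in the Space of Probability Measures* (2nd ed.). Birkhäuser, Basel.

[2] Antoch, J. and Hušková, M. (2001). Permutation tests in change point analysis. *Statistics and Probability Letters* **53**, 37–46.

[3] Bártfai, P. (1966). Die Bestimmung der zu einem wiederkehrenden Prozess gehörenden Verteilungsfunktion aus den mit Fehlern behafteten Daten einer einzigen Realisation. *Studia Scientiarum Mathematicarum Hungarica* **1**, 161–168.

[4] Bhattacharjee, C. and Goldstein, L. (2016). On strong embeddings by Stein's method. *Electronic Journal of Probability* **21**.

[5] Billingsley, P. (1968). *Convergence of Probability Measures.* Wiley, New York.

[6] Bonis, T. (2020). Stein's method for normal approximation in Wasserstein distances with application to the multivariate central limit theorem. *Probability Theory and Related Fields* **178**, 827–860.

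[7] Callen, H.B. (1963). A note on Green functions and the Ising model. *Physics Letters* **4**, 161.

[8] Chatterjee, S. (2012). A new approach to strong embeddings. *Probability Theory and Related Fields* **152**, 231–264.

[9] Einmahl, U. and Mason, D.M. (1992). Approximations to permutation and exchangeable processes. *Journal of Theoretical Probability* **5**, 101–126.

[10] Fang, X. and Koike, Y. (2023). From $p$-Wasserstein bounds to moderate deviations. *Electronic Journal of Probability* **28**.

[11] Fang, X., Su, Z.-Y., Wang, J. and Wang, X. (2026). Sharp fourth-moment Wasserstein CLT bounds. arXiv:2610.35354.

[12] Hjort, N.L. and Koning, A.J. (2002). Tests for constancy of model parameters over time. *Journal of Nonparametric Statistics* **14**, 113–132; arXiv:2605.16335.

[13] Hoeffding, W. (1963). Probability inequalities for sums of bounded random variables. *Journal of the American Statistical Association* **58**, 13–30.

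[14] Horváth, L. and Parzen, E. (1994). Limit theorems for Fisher-score change processes. In: *Change-Point Problems*, IMS Lecture Notes **23**, 157–169.

[15] Komlós, J., Major, P. and Tusnády, G. (1975, 1976). An approximation of partial sums of independent RV's, and the sample DF, I and II. *Zeitschrift für Wahrscheinlichkeitstheorie und verwandte Gebiete* **32**, 111–131; **34**, 33–58.

[16] Mies, F. and Steland, A. (2023). Sequential Gaussian approximation for nonstationary time series in high dimensions. *Bernoulli* **29**; arXiv:2203.03237.

[17] Otto, F. and Villani, C. (2000). Generalization of an inequality by Talagrand and links with the logarithmic Sobolev inequality. *Journal of Functional Analysis* **173**, 361–400.

[18] Pinelis, I. (1994). Optimum bounds for the distributions of martingales in Banach spaces. *Annals of Probability* **22**, 1679–1706.

[19] Pisier, G. (1986). Probabilistic methods in the geometry of Banach spaces. *Lecture Notes in Mathematics* **1206**, 167–241.

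[20] Ruan, Y. (2026). Simultaneous coordinate-wise Wasserstein central limit theorem in high dimensions. arXiv:2611.33258.

[21] Sakhanenko, A.I. (1985). Convergence rate in the invariance principle for non-identically distributed variables with exponential moments. In: *Advances in Probability Theory: Limit Theorems for Sums of Random Variables*, 2–73.

[22] Ye, H. and Austern, M. (2025). Computable bounds for strong approximations with applications. arXiv:2508.03833.

[23] Zaitsev, A.Yu. (2002). Estimates for the strong approximation in multidimensional central limit theorem. *Proceedings of the ICM, Beijing*, Vol. III, 107–116; arXiv:math/0304373.

[24] Zhai, A. (2018). A high-dimensional CLT in $W_2$ distance with near optimal convergence rate. *Probability Theory and Related Fields* **170**, 821–845.

## Appendix: coupling a sum of random signs

Here we prove Lemma 1. Constants may depend on $K$. Write $S=\sum\varepsilon_jv_j$. We use Khintchine's inequality $\|\sum\varepsilon_jb_j\|_r\le(r\sum b_j^2)^{1/2}$ and the Maurey–Pisier inequality [19, Theorem 2.2]. The latter gives, for a smooth Lipschitz function $f$ and a standard normal vector $Z$,
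$$\|f(Z)-\mathrm Ef(Z)\|_r\le C\sqrt r\,\bigl\||\nabla f(Z)|\bigr\|_r .$$

*A.1. The case $V\le2aI$.* We construct a coupling with
$$\|\omega^\top(S-G)\|_r\le C\bigl\{r+|(V-aI)\omega|^2/a\bigr\}. \tag{A.1}$$

Let $Z$ be standard normal in $\mathbb R^p$ and independent of the signs. For $\sigma\ge1$, put
$$X_\sigma=\frac{S+\sigma Z}{(1+\sigma^2/a)^{1/2}},\qquad g_\sigma(x)=\mathrm E\Bigl[\frac{dX_\sigma}{d\sigma}\Bigm|X_\sigma=x\Bigr].$$
Differentiation gives
$$g_\sigma(X_\sigma)=-\frac\sigma a\Bigl(1+\frac{\sigma^2}a\Bigr)^{-3/2}\mathrm E\Bigl[S-\frac a\sigma Z\Bigm|X_\sigma\Bigr]. \tag{A.2}$$

The laws of the $X_\sigma$ solve the continuity equation with velocity field $g_\sigma$. This field is a linear function of $x$ plus a multiple of $\mathrm E[S\mid X_\sigma=x]$. Since $S$ is bounded, the field is smooth and globally Lipschitz in $x$, locally uniformly in $\sigma$. A solution of such an equation is transported by the flow of its field [1, Proposition 8.1.8]. Thus the solution of $d\tilde X_\sigma/d\sigma=g_\sigma(\tilde X_\sigma)$, started at $\tilde X_1=X_1$, has the law of $X_\sigma$ for each $\sigma$.

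We show below that its speed is integrable. It then converges to a limit $G$, which is $N_p(0,aI)$ because $X_\sigma\to\sqrt aZ$. Since $\|\omega^\top(X_1-S)\|_r\le C\sqrt r$, we obtain
$$\|\omega^\top(S-G)\|_r\le C\sqrt r+\int_1^\infty\|\omega^\top g_\sigma(X_\sigma)\|_r\,d\sigma. \tag{A.3}$$

Put $\gamma_j=\omega^\top v_j$ and $s_j=|v_j|/\sigma$. The assumptions give
$$\sum\gamma_j^2|v_j|^l\le Ca\qquad\text{for }l=0,2,4. \tag{A.4}$$
By Bayes' formula, the conditional mean of $\varepsilon_j$, given $X_\sigma$ and the other signs, is $\tanh\zeta_j$, where
$$\zeta_j=v_j^\top Z/\sigma+\varepsilon_js_j^2 .$$
This is the identity known for Ising spins as Callen's [7]. It follows that
$$\mathrm E\Bigl[\omega^\top\Bigl(S-\frac a\sigma Z\Bigr)\Bigm|X_\sigma\Bigr]=\mathrm E\Bigl[\frac{\omega^\top(V-aI)Z}\sigma+H\Bigm|X_\sigma\Bigr],\qquad H=\sum\gamma_j\bigl(\tanh\zeta_j-v_j^\top Z/\sigma\bigr).$$
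The first term inside the last expectation is normal, with $L^r$ norm at most $\sqrt r\,|(V-aI)\omega|/\sigma$.

Next, $\mathrm E[H\mid\varepsilon]=\sum\varepsilon_j\gamma_j\nu_j$, where $\nu_j=\mathrm E\tanh(s_jZ_1+s_j^2)$. Since $\tanh$ is odd, bounded by 1 and 1-Lipschitz, $|\nu_j|\le\min(1,s_j^2)\le s_j$. Khintchine's inequality and (A.4) give
$$\|\mathrm E[H\mid\varepsilon]\|_r\le C\sqrt{ra}/\sigma .$$

For the fluctuation about this mean, note that $\nabla_ZH=-\sigma^{-1}\sum\gamma_j\tanh^2(\zeta_j)\,v_j$. As $V\le2aI$,
$$|\nabla_ZH|^2\le\frac{2a}{\sigma^2}\sum\gamma_j^2\tanh^4\zeta_j .$$
Moreover $\|\tanh\zeta_j\|_{2r}\le\min(1,C\sqrt r\,s_j)$. Minkowski's inequality in $L^{r/2}$ and (A.4) therefore give
$$\bigl\||\nabla_ZH|\bigr\|_r\le C\,\frac a\sigma\min\Bigl(1,\frac r{\sigma^2}\Bigr).$$
Apply the Maurey–Pisier inequality given the signs, and insert the three bounds in (A.2). Conditional expectation contracts $L^r$, so
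$$\|\omega^\top g_\sigma(X_\sigma)\|_r\le C\sqrt r\Bigl\{\Bigl(1+\frac{\sigma^2}a\Bigr)^{-3/2}\frac{|(V-aI)\omega|+\sqrt a}a+\min\Bigl(1,\frac r{\sigma^2}\Bigr)\Bigr\}.$$

Over $(0,\infty)$, the functions $(1+\sigma^2/a)^{-3/2}$ and $\min(1,r/\sigma^2)$ have integrals $\sqrt a$ and $2\sqrt r$. So the speed is integrable, and (A.3) is at most $C\sqrt r\,|(V-aI)\omega|/\sqrt a+Cr$. This proves (A.1).

*A.2. The general case.* Let $T=\{2a(V+aI)^{-1}\}^{1/2}$, and take $z=(V-aI)(V+aI)^{-1}\omega$ as in (3.2). The vectors $Tv_j$ satisfy the hypothesis of the lemma with a larger $K$, since $|Tv_j|\le\sqrt2\,|v_j|$. Their matrix is
$$\tilde V=2aV(V+aI)^{-1}\le2aI,\qquad\text{and}\qquad(\tilde V-aI)\omega=az .$$
By (A.1) there is a coupling with $\|\omega^\top(TS-G)\|_r\le C(r+a|z|^2)$.

In an eigenbasis of $V$ we have $|1-T|\le|1-T^2|$ entrywise, and $(I-T^2)\omega=z$. Khintchine's inequality then gives
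$$\|\omega^\top(S-TS)\|_r\le(r\,z^\top Vz)^{1/2}\le r+z^\top Vz .$$
Adding the two bounds, and using $\Phi(V,a)=z^\top Vz+a|z|^2$, proves Lemma 1. ∎
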